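# The ending lamination theorem beyond finite generation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Ending Lamination Theorem to hyperbolic 3-manifolds with finitely many ends, each of which is either tame or cut off by incompressible surfaces of bounded complexity. The fundamental group may be infinitely generated, cusps are allowed, and nothing is assumed about the topology or geometry between the cutting surfaces. The non-tame ends carry no invariant: any two hyperbolic structures are asymptotically isometric on them.

## 1. Results

Hyperbolic 3-manifolds $N=\mathbb H^3/\Gamma$ are complete and oriented, with $\Gamma$ nonabelian. Fix $\varepsilon>0$ much smaller than the Margulis constants in dimensions 2 and 3. Let $N_0$ be the complement of the open $\varepsilon$-cusps.

A *neighbourhood* of an end of $N_0$ is always a closed subset which is a codimension-zero submanifold, with frontier a compact properly embedded surface. Neighbourhoods of an isolated end contain no other end. We call a compact surface *incompressible* if each component is $\pi_1$-injective and has $\chi<0$. As usual, $\chi_-$ is the sum of $\max(0,-\chi)$ over components.

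An end is *tame* if it has a neighbourhood $Y\times[0,\infty)$, and *wild* otherwise. A tame end is geometrically finite or degenerate [Bon, Ca1]. Its *end invariant* is, respectively, a conformal structure or an ending lamination on $Y$. If $\Gamma$ is finitely generated, then $N_0$ has finitely many ends, all tame [Ag, CG].

### Previous work

The main theorem of Rees [Re, Theorem 1.1] is the following. It is due to Minsky and Brock–Canary–Minsky [Mi, BCM]; see also Bowditch [Bow].

**Theorem 0 (Ending Lamination Theorem).** *Suppose $\pi_1N$ is finitely generated. An orientation-preserving homeomorphism $N_0\to N_0'$ that preserves end invariants is homotopic to the restriction of an isometry $N\to N'$.*

For infinitely generated groups, the strongest uniqueness theorems I know concern two special families.

* Ohshika and Soma [OS, Theorem D] classify geometric limits of Kleinian surface groups.
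* Brock, Minsky, Namazi and Souto [BMNS] prove uniqueness for possibly infinite gluings of pieces from a *finite list*, by maps with *bounded combinatorics* and *large heights*.

Existence is known much more generally. Extending Souto–Stover [SS], Cremaschi [Cr] characterised hyperbolizability for manifolds exhausted by compact hyperbolizable pieces with incompressible boundary components of bounded genus. The rigidity theorems of Sullivan [Su] and McMullen [Mc] apply to infinitely generated groups, but they assume that a quasiconformal conjugacy is already given.

### What is new

**Definition.** An isolated end of $N_0$ has *finite genus* if it has arbitrarily small neighbourhoods whose frontiers are incompressible and have uniformly bounded $\chi_-$.

**Theorem A.** *Suppose $N_0$ has finitely many ends, each tame or of finite genus. Let $N'$ be any hyperbolic 3-manifold. An orientation-preserving homeomorphism $f:N_0\to N'_0$ that preserves the end invariants of the tame ends is homotopic to the restriction of an isometry $N\to N'$.*

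Theorem 0 is the case with no wild ends, and we use it to treat the tame ends. The main step is the following local result, which assumes nothing about the other ends.

**Theorem B.** *Let $f:N_0\to N_0'$ be an orientation-preserving homeomorphism and let $e$ be a wild end of finite genus. On some neighbourhood of $e$, the map $f$ is homotopic to a homeomorphism onto a neighbourhood of $f(e)$ whose local bilipschitz constant tends to $1$ at $e$.*

**Corollary C.** *Suppose $N$ has no cusps and no tame ends, and is exhausted by compact submanifolds $K_n$ with incompressible boundary and $\chi(\partial K_n)$ bounded. Then every homeomorphism from $N$ to a hyperbolic 3-manifold is homotopic to an isometry.*

Corollary C applies to every connected infinite cyclic cover of a closed hyperbolic 3-manifold that does not come from a fibration. It also applies to every infinite chain of compact acylindrical hyperbolizable manifolds with closed boundary components of bounded genus at least two, all of them glued, two per piece. These chains are hyperbolic by [Cr]. The pieces may all be different, and the gluing maps are arbitrary.

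Some finiteness hypothesis is needed. Take an infinitely generated Schottky group whose discs accumulate on a Cantor set of positive area. That set lies in the limit set and is disjoint from its translates. A nonzero Beltrami coefficient on it therefore gives a nontrivial deformation that fixes the conformal boundary. I do not know whether incompressibility can be dropped from the definition above. The results of [OS] and [BMNS] allow infinitely many ends, so they are not contained in Theorem A.

### Method

We minimise the volume enclosed by hyperbolic surfaces homotopic to a distant cutting surface. Since the end is wild, these surfaces cannot retreat into a compact set. The barycentre maps of Besson–Courtois–Gallot [BCG], applied in both directions, show that the minima for $N$ and $N'$ differ by a bounded amount. The barycentre map therefore loses only finitely much volume on the whole end, and so is asymptotically isometric.

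We also use Gromov–Thurston straightening and barycentric simplices as in [LS]. Soma [So] relates bounded volume difference to rigidity of tame ends by a different method.

## 2. Preliminaries

We assume $N_0$ is noncompact. Let $r:N\to N_0$ be the retraction along rays orthogonal to $\partial N_0$, and put $K^+=r^{-1}(K)$. A map is *vertical* if it takes each such ray isometrically onto such a ray. Interiors and frontiers of subsets of $N_0$ are taken in $N_0$.

We take $f$ smooth on $N_0$, extend it vertically, and use it to transport topological objects to $N'$, where they carry primes. Maps homotopic to $f$ or to an inclusion come with their equivariant lifts. The volume form is $\omega$.

Call a set *elementary* if the fundamental group of each component has abelian image in $\Gamma$. The manifold $N_0$ is irreducible and has no essential discs, annuli or tori. This gives the following standard fact.

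**(T)** A compact connected orientable properly embedded surface in $N_0$ with $\chi\ge0$ is the frontier of a compact elementary submanifold.

Consequently a compact submanifold $R\subset N$ bounded by spheres and tori is elementary. Indeed, shrink the cusps to miss $R$. Each component of $R$ then lies on the elementary side of one of its boundary components, since otherwise $N_0$ would be compact.

A null-homologous Lipschitz map $z$ from a closed oriented surface to $N$ has a *degree function* $d_z$. This is the compactly supported integer-valued function, locally constant off the image of $z$, whose boundary as a current is $z$. Its total variation is at most $\operatorname{Area}(z)$. If $z$ extends over a compact 3-manifold, $d_z$ is the local degree of the extension. Put $\operatorname{vol}(z)=\int d_z\,\omega$. A homotopy $h$ changes $\operatorname{vol}(z)$ by $\int h^*\omega$.

**Lemma 1.** *(a) A compact elementary submanifold $R\subset N$ has $\operatorname{vol}R\le\frac12\operatorname{Area}\partial R$.*

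*(b) For each $V$ there is $C$ such that every bounded set $O\subset N$ of volume at most $V$ satisfies $\operatorname{vol}O\le C\operatorname{Per}O$.*

*Proof.* (a) An abelian group preserves a vector field of divergence 1 and norm at most $\frac12$. Take $\frac12\tanh\rho\,\partial_\rho$, with $\rho$ the distance to an axis, or half the gradient of a Busemann function.

(b) We may assume $\operatorname{Per}O$ is small. Consider the balls $B$ of radius $\varepsilon/4$ centred in the thick part, which is connected and unbounded. By the relative isoperimetric inequality, $O$ fills exactly half of none of them. Hence it fills less than half of each, and $\operatorname{vol}(O\cap B)\le C\operatorname{Per}(O;B)$. Summing over a net bounds the volume of the part of $O$ within $\varepsilon/8$ of the thick part.

Now cut off the vector fields of (a) on the thin components. This writes $\omega=d\Theta+\omega_1$, with $\Theta,\omega_1$ bounded and $\omega_1$ supported within $\varepsilon/8$ of the thick part. Integrate over $O$. ∎

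## 3. Minimal cuts

In Sections 3–6, $e$ is a wild end of finite genus. A *cut* is the frontier $S$ of a neighbourhood of $e$, such that every component of $S$ has $\chi<0$. Its *complexity* is $(-\chi(S),-|\partial S|)$, ordered lexicographically.

Let $E$ be a connected neighbourhood of $e$ with nonempty incompressible frontier, so that $E$ is $\pi_1$-injective. Given a neighbourhood inside $\operatorname{int}E$, delete the components with $\chi\geq 0$ from its frontier. What remains is a cut, because the regions given by (T) cannot contain a frontier component of $E$.

The least complexity of a cut in $\operatorname{int}E$ is nondecreasing as $E$ shrinks, and takes finitely many values. Choose $E$ so that it has stabilised. Then choose neighbourhoods $E\supset E_1\supset E_2\supset\cdots$, each in the interior of the previous one and with empty intersection, whose frontiers $S_n$ are cuts of least complexity. Put $g=-\chi(S_n)$. Minimality gives:

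* **(C1)** The frontier of any neighbourhood of $e$ in $\operatorname{int}E$ has $\chi_-\ge g$.
* **(C2)** No nonempty union of components of $S_n$ is the frontier of a compact submanifold of $\operatorname{int}E$. In particular $E_n$ is connected.
* **(C3)** $S_n$ is incompressible. A nontrivial loop in $S_n$ that is homotopic in $E$ into $\partial N_0$ is peripheral in $S_n$.

For (C3), a compression would lower $\chi_-$. If the second assertion failed, the annulus theorem would give an embedded annulus in $E$ from a nonperipheral curve of $S_n$ to $\partial N_0$, with interior disjoint from $S_n$. Surgery along it preserves $\chi$ and adds two boundary curves.

Let $M\to N$ be the cover with group $\pi_1E$, and let $M_0$ be the preimage of $N_0$. We regard $E$ as a subset of $M_0$.

* **(C4)** No component of $M_0-E_n$ is relatively compact.

Otherwise, by (C2), some component of $\overline{M_0-E}$ is compact. Since $E$ carries $\pi_1M$, this component has connected frontier $Y$ and fundamental group $\pi_1Y$. By [He, Theorem 10.5] it is $Y\times I$. This puts an incompressible copy of $Y$ in $\partial M_0$, which is impossible.

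Put $W_{k,n}=\overline{E_k-E_n}$. Then $\partial W_{k,n}=S_k\cup S_n\cup Q$, where $Q\subset\partial N_0$ consists of tori and boundedly many annuli.

**Lemma 2.** *Let $z:\partial W_{k,n}\to M$ be homotopic to the inclusion and equal to it on $S_k$. Suppose $rz(Q)\subset\partial M_0$ and $rz(S_n)\subset E_m$, where $m>k$. Then $d_z=\mathbf 1_{E_k}$ almost everywhere on $M_0-E_m$. If $z|S_k$ is some other fixed map, the same holds outside a fixed compact set.*

*Proof.* On $M_0-\partial M_0-E_m$ the two functions have the same boundary $S_k$. Their difference is thus locally constant, and it has relatively compact support. It vanishes by (C4). For the last statement, discard the image under $r$ of the geodesic homotopy from $z|S_k$ to the inclusion. ∎

Let $X$ be a complete hyperbolic surface of finite area, possibly disconnected. Remove the cusp neighbourhoods with boundary length $\varepsilon/4$ to obtain $X_0$. Each closed geodesic of length at most $\varepsilon/8$ has a *collar* with boundary curves of length $\varepsilon/4$. Removing these from $X_0$ leaves $X_{\rm th}$. Its components have nonabelian fundamental group, and diameter bounded in terms of $\chi(X)$.

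Let $u:S_n\to N$ be homotopic to the inclusion. We call $u$

* *hyperbolic* if it is 1-Lipschitz for some identification $S_n\cong X_0$;
* *tight* if, for some such identification, it is 2-Lipschitz on $X_{\rm th}$ and sends the collars and $\partial X_0$ into the $\varepsilon$-thin part.

Hyperbolic maps are tight. The next lemma is where wildness is used.

**Lemma 3.** *Given $m$, for all large $n$ every tight map $u$ of $S_n$, lifted to $M$, satisfies $ru(S_n)\subset E_m$.*

*Proof.* Let $Y$ be a component of $S_n$. Remove the collars whose cores are parabolic in $N$, and call the remaining components *pieces*.

A piece consists of boundedly many components of $X_{\rm th}$ and collars. Each of the former has image of bounded diameter, and this image meets $M_0$ because its group is nonabelian. Each of the latter maps into a member of a locally finite family of compact solid tori, the finite covers in $M$ of Margulis tubes of $N$. So all pieces whose $ru$-image meets $S_m$ map into one compact set, independent of $n$ and $u$. Hence there is $m_1>m$ such that $ru$ maps every piece either into $E_m$ or off $E_{m_1}$.

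Suppose some piece maps into $E_m$. Its boundary curves are homotopic into $E\cap\partial M_0$ in $M$, and hence in $E$. By (C3) the piece is all of $Y$, as desired.

Suppose instead that all pieces map off $E_{m_1}$. The removed collars and $\partial Y$ map into $\partial M_0$. Only finitely many components of $\partial M_0$ meet both $E_{m_1}$ and its complement, and they are annuli or tori. So the collars can be homotoped in $\partial M_0$, rel boundary, off $E_k$, for some $k>m_1$ independent of $n$ and $u$. Thus the inclusion $(Y,\partial Y)\to(M_0,\partial M_0)$ is homotopic, as a map of pairs, off $E_k$.

Let $n>k$, and lift this homotopy to the cover of $M_0$ with group $\pi_1Y$. Its local degree has compact support. On the preimage of $E_k$, it jumps across the homeomorphic lift of $Y$ and nowhere else. It is therefore a nonzero constant on a component of the preimage of $E_k-Y$ adjacent to this lift, and that component is relatively compact. So some component $P$ of $E_k$ cut along $Y$ is compact, and $\pi_1Y$ has finite index in $\pi_1P$.

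By [He, Theorem 10.5], $P$ is either $Y\times I$ or a twisted $I$-bundle with horizontal boundary $Y$. In the twisted case its frontier is $Y$, contradicting (C2). In the product case, the rest of $\partial P$ consists of components of $S_k$ and annuli of $\partial N_0$. These annuli are peripheral by (C3). So $Y$ is parallel in $E_k$ to a component of $S_k$.

If this happened for infinitely many $n$, one component $Y_0$ of $S_k$ would occur infinitely often. A subsequence of the product regions would be nested, with union a neighbourhood $Y_0\times[0,\infty)$ of $e$. But $e$ is wild. ∎

## 4. Admissible maps

Put $\Sigma=S_1$ and $W_n=W_{1,n}$, and write $\partial W_n=\Sigma\cup S_n\cup Q_n$. A Lipschitz map $z:\partial W_n\to N$ homotopic to the inclusion is *admissible* if

* $z|\Sigma$ is the inclusion and $z|S_n$ is hyperbolic;
* $z(Q_n-\Sigma)\subset N-N_0$ and $\operatorname{Area}(z|Q_n)\le A$.

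The constant $A$ is fixed in Lemma 6. From now on, $C$ denotes constants independent of $n$, of $z$, and of the parameter $s$ introduced below. Admissible maps have area at most $C$. Lemmas 2 and 3, projected to $N$, show that for each $m>1$ and all large $n$, every admissible $z$ satisfies

$$d_z=\mathbf 1_{E_1}\quad\text{a.e. on }N_0-E_m. \tag{1}$$

Since $z$ need not be embedded, $d_z$ may be negative elsewhere. Minimality of the cuts controls its negative part $d_z^-$.

**Lemma 4.** *For large $n$, every admissible $z$ satisfies $\int d_z^-\le C$.*

*Proof.* Take $n$ so large that $rz(S_n)\subset E_3$. The image of $z$ misses $S_2$ and meets $N_0$ only in $\operatorname{int}E$. Since it has bounded area, we can cover it by the interiors of finitely many small balls in general position, whose union $U$ has these same two properties and satisfies $\operatorname{Area}\partial U\le C$ and $\operatorname{vol}U\le1$.

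By Gabai [Ga, Corollary 6.18], the singular and embedded Thurston norms of a compact oriented 3-manifold agree. So $z$ is homologous in $U$ to an embedded closed oriented surface $Z$ with
$$\chi_-(Z)\le\chi_-(\partial W_n)=2g.$$
We have $d_Z=d_z$ off $U$, and $Z$ is the disjoint union of the surfaces $Z_j=\partial\{d_Z\ge j\}$.

We claim that $\chi_-(Z_1)\ge2g$. By (1), the compact region $R=\overline{\{d_Z\ge1\}}$ contains a neighbourhood of $S_2$, and $R\cap N_0\subset\operatorname{int}E$. Make $\partial R$ transverse to $\partial N_0$, and remove inessential intersection curves by surgery along innermost discs of $\partial N_0$. These discs miss $S_2$ and the frontier of $E$, whose boundary curves are essential. So the stated properties of $R$ persist, and $\chi_-(\partial R)$ does not increase.

The remaining intersection curves are essential in $N$, so $\chi_-(\partial R)\ge\chi_-(\partial R\cap N_0)$. The latter surface is the disjoint union of the frontiers of two neighbourhoods of $e$, namely $E_2\cup(R\cap N_0)$ and $\overline{E_2-R}$. The claim follows from (C1).

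Every other $Z_j$ therefore consists of spheres and tori, and $\{d_Z<0\}$ is elementary. Its subset $\{d_z<0\}-U$ has boundary in $\partial U$. Lemma 1(a) gives $\operatorname{vol}\{d_z<0\}\le C$. By Lemma 1(b) and the coarea formula,
$$\int d_z^-=\sum_{j\ge1}\operatorname{vol}\{d_z\le-j\}\le C\sum_{j\ge1}\operatorname{Per}\{d_z\le -j\}\le C\operatorname{Area}(z).\qquad ∎$$

## 5. Comparing volumes

### Barycentre maps

We recall the construction of [BCG] in the form we need. Let $\mathcal V$ be a countable $\Gamma$-set with counting measure, and put $\mathcal Y=\tilde N\sqcup\tilde N'\sqcup\mathcal V$. Let $p:\mathcal Y\to\tilde N'$ be equivariant, equal to $\tilde f$ on $\tilde N$ and to the identity on $\tilde N'$. Let $\mathbb S$ be the unit sphere of $L^2(\mathcal Y)$, and $\mathbb S_+$ its subset of nonnegative functions.

Write $\nu_q$ for the visual probability measure at $q\in\tilde N'$, and $b_\theta$ for the Busemann functions. For $\psi\in\mathbb S$ put $\mu_\psi=\int\psi(y)^2\nu_{p(y)}\,dy$. This measure has no atoms, so $\int b_\theta\,d\mu_\psi(\theta)$ has a unique minimum point $\beta(\psi)$. The map $\beta:\mathbb S\to\tilde N'$ is smooth and equivariant.

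The function $\int b_\theta\,d\nu_q$ is a strictly increasing function of the distance from $q$. So if $\psi$ has finite support in $\mathcal V$, then $\beta(\psi)$ lies in the convex hull of $p(\operatorname{supp}\psi)$.

For $1<s\le2$, define $\Phi_s:\tilde N\to\mathbb S_+\cap L^2(\tilde N)$ by
$$\Phi_s(x)(y)=c_s(\cosh d(x,y))^{-s}.$$
Differentiating, and using rotational symmetry, shows that $d\Phi_s$ multiplies lengths by a constant $\lambda_s\le s/\sqrt3$. Define $\Phi_s'$ on $\tilde N'$ in the same way. By symmetry, $\beta\Phi_s'=\mathrm{id}$.

The map $\beta\Phi_s$ descends to a map $F_s:N\to N'$ homotopic to $f$ and independent of $\mathcal V$. Let $J_s$ be its signed Jacobian.

**Lemma 5** (after [BCG]). *We have $|\beta^*\omega|\le\sqrt{27}$ and $|J_s|\le s^3$. If $s$ and $J_s(x)$ are close to $1$, then $dF_s(x)$ is close to an orientation-preserving isometry, and the second derivative of $F_s$ at $x$ is bounded by a universal constant.*

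*Proof.* At $\beta(\psi)$ put $H=\int db_\theta\otimes db_\theta\,d\mu_\psi$, which has trace 1. Differentiating $\int db_\theta\,d\mu_\psi=0$ gives $(I-H)\,d\beta=-2L$, where
$$Lv=\iint\psi(y)v(y)\,db_\theta\,d\nu_{p(y)}(\theta)\,dy.$$
By Cauchy–Schwarz, $LL^*\le H$.

Let $a,b,c$ be the eigenvalues of $H$ and put $D=abc\le1/27$. Then
$$\det(I-H)=ab+bc+ca-D\ge\sqrt{3D}-D.$$
So on any 3-plane,
$$|\beta^*\omega|\le\frac{8\sqrt D}{\det(I-H)}\le\frac8{\sqrt3-\sqrt D}\le\sqrt{27}.$$
This gives both bounds.

If $s$ and $J_s(x)$ are near 1, all these inequalities are nearly sharp. Then $H$ is near $I/3$, $\lambda_s$ is near $1/\sqrt3$, and $\sqrt3L$ is nearly isometric on the image of $d\Phi_s$. So $dF_s(x)$ is nearly isometric. Finally, $(I-H)^{-1}$ is then bounded, the derivatives of $db_\theta$ are bounded, and the first two $x$-derivatives of $\Phi_s(x)(y)^2$ are bounded by a multiple of that function. Differentiating once more bounds the second derivative. ∎

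### Transfer of admissible maps

A map of a triangulated surface is *straight* if it takes each simplex to the geodesic simplex spanned by its lifted vertices. The point of the next lemma is that no Lipschitz bound on $F_s$ is needed.

**Lemma 6.** *The constant $A$ can be chosen so that admissible maps to $N$ and to $N'$ exist for every $n>1$, and the following holds. For every admissible $z:\partial W_n\to N$ and $1<s\le2$, there is an admissible $z':\partial W_n\to N'$ with*
$$\Big|\operatorname{vol}(z')-\int d_zJ_s\Big|\le C.$$
*The same holds with $N$ and $N'$ exchanged.*

*Proof.* Note that $\int d_zJ_s=\operatorname{vol}(F_sz)$.

*Step 1: a homotopy in $\mathbb S_+$.* Let $Z$ be $\partial W_n$ without its torus components. Let $X$ be the hyperbolic surface associated with $z|S_n$, and put $Z_{\rm th}=\Sigma\cup X_{\rm th}$. The complement $Z-Z_{\rm th}$ consists of boundedly many annuli.

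Extend a fixed triangulation of $\Sigma$ to a triangulation $\tau$ of $Z$ with boundedly many triangles, in which $X_{\rm th}$ is a subcomplex whose triangles are uniformly bilipschitz to the standard one. This is possible because $X_{\rm th}$ has bounded geometry and area. The bounds do not depend on $A$.

Let $\mathcal V$ be the vertex set of the induced $\Gamma$-cover of $Z$. Map this cover to $\mathbb S_+\cap\ell^2(\mathcal V)$ by normalised barycentric coordinates, and call the map $\sigma$. On the torus components of $\partial W_n$ put $\sigma=\Phi'_s\tilde t$, where $t$ maps them to horospherical tori in the corresponding cusps of $N'$, of total area at most 1. Define
$$h=\cos\vartheta\,\Phi_s\tilde z+\sin\vartheta\,\sigma,\qquad\vartheta\in I=[0,\pi/2].$$
The two summands are orthogonal, so $h$ takes values in $\mathbb S_+$. The map $\beta h$ descends to a homotopy from $F_sz$ to $\beta\sigma$.

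*Step 2: this homotopy sweeps out bounded volume.* Over each triangle of $Z_{\rm th}$, the map $h$ is uniformly Lipschitz. By Lemma 5 these triangles contribute at most $C$.

Let $B$ be one of the remaining annuli or tori. We claim that
$$\Big|\int_{B\times I}(\beta h)^*\omega\Big|\le C\operatorname{Area}\big(h|\partial(B\times I)\big). \tag{2}$$
Let $j\in\{1,2\}$ be the rank of $\pi_1B$. In the universal cover of $B\times I$, take a box made of $k^j$ fundamental domains. On its boundary, $h$ has area
$$k^j\operatorname{Area}\big(h|\partial(B\times I)\big)+O(k^{j-1}).$$
Cone this boundary to a point of $\mathbb S_+$. Since $\mathbb S_+$ has diameter $\pi/2$, the volume of the cone is at most $\pi/2$ times that area. Since $\omega$ is exact on $\tilde N'$, the integrals of $\beta^*\omega$ over the box and the cone agree. Apply Lemma 5, divide by $k^j$, and let $k\to\infty$. This proves (2).

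The right-hand sides of (2) have bounded sum, because $z$ and $\sigma$ have bounded total area and $\partial B\subset Z_{\rm th}$.

Let $z_1$ be straight for $\tau$, with vertices given by $p$, and equal to $t$ on the tori. Both $z_1$ and $\beta\sigma$ send each triangle into the same geodesic triangle, so $\operatorname{vol}(z_1)=\operatorname{vol}(\beta\sigma)$. We conclude that $|\operatorname{vol}(z_1)-\operatorname{vol}(F_sz)|\le C$.

*Step 3: return to a hyperbolic surface.* We choose another triangulation $\tau_0$ of $Z$, allowing loops and multiple edges, and a map $z_2$ that is straight for it. On $\Sigma$ we keep $\tau$, with vertices placed by $f$. On the tori we keep $t$.

On a closed component of $S_n$, take a one-vertex triangulation with an edge that is loxodromic in $N'$. Four candidates suffice. Indeed, one of the curves $b,a,ab,ab^2$ in a one-holed torus is loxodromic: if $b$ is parabolic, then $\operatorname{tr}(ab^j)$ is, up to sign, a nonconstant affine function of $j$. Put the vertex at a generic point of the axis of that edge. This is the usual simplicial hyperbolic surface [Bon, Ca1], with cone angle at least $2\pi$. By the Ahlfors–Schwarz lemma, the map is 1-Lipschitz for the conformally equivalent hyperbolic metric.

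On a component with boundary, take an ideal triangulation and send its vertices to the parabolic fixed points. This gives a pleated surface of finite area. Truncate its triangles to geodesic hexagons, beyond the horocycles of length $\varepsilon/4$, and subdivide the hexagons into triangles. Finally, triangulate the annuli of $Q_n$ without new vertices. Their straight images lie in the closed cusps, since horoballs are convex.

There are finitely many combinatorial types of $(Z,\Sigma,S_n,\tau)$. Fix the candidates for $\tau_0$ once for each type. The fundamental cycles of $\tau$ and $\tau_0$ then cobound one of finitely many singular chains in $Z\times[0,1]$. Straighten its image under a homotopy from $z_1$ to $z_2$. Geodesic tetrahedra have bounded volume, so $|\operatorname{vol}(z_1)-\operatorname{vol}(z_2)|\le C$.

Now absorb into $Q_n$ the parts of the pleated surfaces beyond the $\varepsilon/4$-horocycles. Move $z_2|\Sigma$ to $f|\Sigma$ by the fixed geodesic homotopy, adding the track of $\partial\Sigma$ to $Q_n$. Push $Q_n-\Sigma$ slightly into the open cusps. These operations change the volume by a bounded amount and produce $z'$.

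The area of $z'|Q_n$ is bounded in terms of $\Sigma$ and the number of triangles of $\tau_0$, independently of $A$. Choose $A$ larger than this bound for both $N$ and $N'$. The construction in this step also shows that admissible maps exist. ∎

**Proposition 7.** *There are $s_n\to1$ and a constant $C$ such that, for every $m$,*
$$\limsup_{n\to\infty}\int_{W_m}(s_n^3-J_{s_n})\le C.$$

*Proof.* Let $V_n$ and $V_n'$ be the infima of $\operatorname{vol}$ over admissible maps of $\partial W_n$ to $N$ and to $N'$. For large $n$ they are finite, by Lemmas 4 and 6. Choose $z$ with $\operatorname{vol}(z)\le V_n+1$. Choose $s=s_n\in(1,1+1/n)$ with $(s^3-1)|\operatorname{vol}(z)|\le1$. Since $0\le s^3-J_s\le16$, Lemmas 6 and 4 give
$$V'_n\le s^3\operatorname{vol}(z)-\int d_z(s^3-J_s)+C\le V_n-\int d_z^+(s^3-J_s)+C.$$
In particular $V_n'\le V_n+C$, and by symmetry $V_n\le V'_n+C$. Hence $\int d_z^+(s^3-J_s)\le C$. By (1), $d_z=1$ on $W_m$ for large $n$. ∎

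## 6. Proof of Theorem B

Choose $\varepsilon_1\ll\varepsilon$ so that hyperbolic maps of the $S_n$ send $X_{\rm th}$ outside the $\varepsilon_1$-thin part. This is possible because components of $X_{\rm th}$ have bounded diameter and nonabelian image.

Let $\mathcal T$ consist of the $\varepsilon$-cusps and those $\varepsilon_1$-Margulis tubes that have radius at least 3. Let $N_*$ be the complement of their union. The injectivity radius is bounded below on $N_*$. We write $o(1)$ for quantities that tend to zero as we approach $e$.

**Step 1: a limit map.** By Lemma 5, for a small fixed $\delta$ and large $n$, the functions $\min(s_n^3-J_{s_n},\delta)$ are uniformly Lipschitz. Pass to a locally uniform limit $\eta$.

Proposition 7 holds for any size of the cusps. Applying it with smaller cusps, we may assume that $\eta$ is integrable on the 2-neighbourhood of some $E_m$. Since $\eta$ is Lipschitz, $\eta=o(1)$ on the 1-neighbourhood of $N_*$.

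Removing disjoint solid tori does not change the ends. So, far out, $N_*$ has a connected neighbourhood of $e$ with nonabelian image in $\Gamma$. Let $O$ be its 1-neighbourhood in $N$. By Lemma 5, on each compact subset of $O$ the first two derivatives of $F_{s_n}$ are eventually bounded by a universal constant.

The equivariant lifts of $F_{s_n}$ cannot diverge, because two fixed noncommuting elements of $\Gamma$ move the image of a base point by a bounded amount. A subsequence therefore converges in $C^1$ to a map $F:O\to N'$ homotopic to $f$. Its derivative is within $o(1)$ of orientation-preserving isometries. By Arzelà–Ascoli, on unit balls of $\tilde N$ centred over $N_*$, the lift $\tilde F$ is within $o(1)$ of an isometry in the $C^1$ sense.

**Step 2: extension over the thin parts.** Let $T\in\mathcal T$, and choose an element $\gamma$ of its group whose displacement on $\partial\tilde T$ is the defining constant $\varepsilon$ or $\varepsilon_1$. Let $T'\subset N'$ be the tube or cusp defined by the same displacement of $\gamma$. Put
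$$\ell(x)=\log\sinh\tfrac12d(x,\gamma x),$$
and define $\ell'$ on $\tilde N'$ in the same way.

For a cusp, $\ell$ is a Busemann function. For a tube, it is a function of the distance $\rho$ to the axis, with derivative between $\tanh\rho$ and $\coth\rho$. By Step 1 and equivariance, $\ell'\tilde F-\ell$ is $o(1)$ in $C^1$ near $\partial\tilde T$.

So we can correct $F$ by $o(1)$ in $C^1$, sliding along normal lines in a collar, so that it takes $\partial T$ into $\partial T'$ and the outside to the outside. Extend $F$ over $T$ as follows.

* If $T$ is a rank-one cusp, then $T'$ is the $\varepsilon$-cusp. Extend vertically.
* If $T$ is a rank-two cusp, then $\partial T\to\partial T'$ is a covering that is an isomorphism on $\pi_1$, hence a $(1+o(1))$-bilipschitz diffeomorphism. Thus $T'$ is within $o(1)$ of the $\varepsilon$-cusp. Correct $F$ again so that they agree, and extend vertically.
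* If $T$ is a tube, then $\partial T\to\partial T'$ is a covering of some degree $k_T\geq1$, which takes the meridian to $k_T$ meridians. Extend it to a covering $T\to T'$ branched over the core.

For large $k$ this defines a vertical map $F:E_k^+\to N'$. It is open away from the frontier, has positive local degrees, and is locally $(1+o(1))$-bilipschitz outside the tubes. It takes the $\varepsilon/4$-thin part into the $\varepsilon$-thin part. Lift it to $M'$.

**Step 3: $F$ is injective near $e$.** Choose admissible maps $z_n$ to $N$ and put $u_n=z_n|S_n$. By Lemma 3, the compact sets $Y_n=ru_n(S_n)$ tend to $e$. By the choice of $\varepsilon_1$, the maps $Fu_n$ are tight for large $n$. Fix $m$. Lemma 3 for $N'$ and verticality give $F(Y_n^+)\subset (E'_m)^+$ for all $n\ge n_0$, with $n_0$ large.

Let $x\in E_k$ be so far out that $d_{z_{n_0}}$ vanishes near $x$. For large $n$, (1) gives $d_{z_n}=1$ near $x$. The function $d_{z_n}-d_{z_{n_0}}$ is locally constant on $N_0-Y_n-Y_{n_0}$, and has compact support in $\operatorname{int}E_k$. So the component $R$ of $N_0-Y_n-Y_{n_0}$ containing $x$ is relatively compact in $\operatorname{int}E_k$.

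The set $F(R^+)$ is open, its frontier lies in $(E'_m)^+$, and its image under $r'$ is relatively compact. By (C4) it misses $M'-(E_m')^+$. This proves that $F$ is proper and that $r'F(x)\to e'$ as $x\to e$.

Now apply Lemma 2 to $F|\partial W_{k,n}$ with $n$ large. It shows that $F$ has degree one over $(E'_l)^+$ for large $l$. Local degrees are positive, so each point of this connected set has exactly one preimage. In particular $k_T=1$ for all sufficiently distant tubes.

Distant cusp tori map onto their counterparts. The finitely many ends of cusp annuli in $e$ map injectively, hence bijectively, to those in $e'$. So $F$ restricts to a homeomorphism between neighbourhoods of $e$ and $e'$.

**Step 4: control in the tubes.** Let $T$ be a distant tube and let $\phi=F|\partial T$. This is a $(1+o(1))$-bilipschitz diffeomorphism of flat tori preserving the meridian. So the radii of $T$ and $T'$ differ by $o(1)$.

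By Step 1, $d\phi$ takes the direction of the short translation $\gamma$ to within $o(1)$ of the corresponding direction on $\partial T'$. Both direction fields are parallel. Hence $d\phi$ is within $o(1)$ of a constant, and so of the linear part of the affine map homotopic to $\phi$. In suitably oriented cylindrical coordinates $(\rho,t,\theta)$, this says $d\phi=I+o(1)$.

In the coordinates $(t,\theta)$ the torus has bounded diameter. So $\phi$ is within $o(1)$, in $C^1$, of an affine map
$$(t,\theta)\mapsto(at+t_0,\ \theta+bt+\theta_0),\qquad a=1+o(1),\quad b=o(1).$$
Redefine $F$ on $T$ using $\phi$ for $\rho\ge2$, the affine map for $\rho\le1$, and linear interpolation in between. Absorb the difference of the radii in $2\le\rho\le3$. The metric is
$$d\rho^2+\cosh^2\!\rho\,dt^2+\sinh^2\!\rho\,d\theta^2,$$
so the result is $(1+o(1))$-bilipschitz. This proves Theorem B. ∎

## 7. Proof of Theorem A

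By Theorem 0, we may assume that there is a wild end.

Call an end $e$ *matched* if there are neighbourhoods $E,E'$ of $e,e'$ and Lipschitz vertical maps $\psi:E^+\to N'$ and $\psi':(E')^+\to N$ such that:

* $\psi$ and $\psi'$ are homotopic to $f$ and $f^{-1}$;
* $r'\psi$ takes $e$ to $e'$, and $r\psi'$ takes $e'$ to $e$;
* near these ends, the lifts of $\psi'\psi$ and $\psi\psi'$ move points a bounded distance.

Wild ends are matched by Theorem B.

### Tame ends are matched

Let $E$ be a product neighbourhood of a tame end $e$, and let $G\subset\Gamma$ be the image of $\pi_1E$. The corresponding covers $N_G,N_G'$ are tame, and $E$ lifts to $N_G$. The lift $f_G$ of $f$ is a homeomorphism preserving cusps.

We first check that $f_G$ preserves degenerate ends and their laminations. Since $N$ has infinite volume, Canary's covering theorem [Ca2] says that $N_G\to N$ is finite-to-one near each degenerate end. So such an end finitely covers an end $e_1$ of $N_0$.

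If $e_1$ were wild, it would have a $\pi_1$-injective neighbourhood whose group contains the image of a surface group with finite index. That group would be finitely generated. The tameness theorem, applied to the corresponding cover, would then make $e_1$ tame. So $e_1$ is tame and degenerate, and its lamination lifts to the one upstairs. The same holds in $N'$, and the check follows from the hypothesis on $f$.

Deform $N_G$ quasiconformally until its conformal end invariants agree with those of $N'_G$. If $e$ is geometrically finite, no deformation is needed on the part $\Omega_e$ of the domain of discontinuity that lies over $e$. Theorem 0 now gives a quasiconformal conjugacy $\varphi_e$ between the two actions of $G$, conformal on $\Omega_e$. By [Mc, Theorem 2.5], it extends to an orientation-preserving bilipschitz diffeomorphism $b:N_G\to N_G'$.

The map $b$ changes the displacement of a parabolic by a bounded factor, and hence depth in a cusp by a bounded amount. It takes vertical rays to within bounded distance of vertical rays. Project its values on the cusp boundaries to the corresponding horospheres, extend vertically, and interpolate in a collar. This gives a Lipschitz vertical map at bounded distance from $b$. Do the same for $b^{-1}$.

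These maps induce a bijection between the ends of the non-cuspidal parts. It agrees with the bijection induced by $f_G$. Indeed, the maps have degree one and are homotopic to $f_G^{\pm1}$ relative to the cusps, and distinct ends have oriented frontiers in distinct relative homology classes. Restricting to $e,e'$ and projecting shows that $e$ is matched.

### A quasiconformal conjugacy

Extend the maps on the ends over the compact remainder of $N_0$, in the homotopy class of $f$ and taking boundary to boundary. This is possible because $\mathbb H^3$ and horospheres are contractible. Then extend vertically, and do the same in the other direction.

We obtain Lipschitz maps $\Psi:N\to N'$ and $\Psi':N'\to N$ whose lifted composites move points a bounded distance. So $\tilde\Psi$ is an equivariant quasi-isometry of $\mathbb H^3$. It has degree one, as one sees in a wild end. Its boundary map $\varphi$ is thus an orientation-preserving quasiconformal conjugacy.

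If $e$ is geometrically finite, each point of $\Omega_e$ has a half-space neighbourhood in the lift of $E^+$. There $\tilde\Psi$ is at bounded distance from $\tilde b$. So $\varphi=\varphi_e$ on $\Omega_e$, and $\varphi$ is conformal on $\Gamma\Omega_e$.

### The conjugacy is conformal

Fix a point of $\tilde N$. Let $\mathcal D\subset S^2$ be the set of endpoints of rays from this point that project to distance-minimising rays in $N$. This is the boundary at infinity of the Dirichlet domain. Sullivan [Su] proved, for arbitrary discrete $\Gamma$, that $\Gamma\mathcal D$ is the dissipative part of the action up to a null set, and that no positive-measure subset of its complement carries an invariant measurable line field. So it suffices to show that $\varphi$ is conformal almost everywhere on $\mathcal D$.

Distinct minimising rays are disjoint after time zero. By the area formula, the minimising rays that meet a Lipschitz surface of area $a$ at some time $\ge t$ have visual area at most
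$$a/\sinh^2t. \tag{3}$$

Choose disjoint neighbourhoods $E$ of the ends. The frontiers of the sets $E^+$ have finite area, so by (3) almost every minimising ray eventually stops crossing them. Discard the countably many rays ending at parabolic points. Almost every remaining ray eventually stays in one $E^+$, and returns to $E$ along a sequence tending to the corresponding end $e$.

Suppose $e$ is wild or degenerate. Then there are closed surfaces $z_n$ of bounded area such that $d_{z_n}\to1$ pointwise on a neighbourhood of $e$. In the wild case take admissible maps, by (1). In the degenerate case, take the hyperbolic surfaces of [Bon, Ca1] that exit $e$ and are homotopic in the end to a level surface. Close them up with a fixed level surface and annuli in the cusps.

Each $d_{z_n}$ has compact support. So, given $t$, each ray heading to $e$ meets $z_n$ after time $t$ for all large $n$. By (3) and Fatou's lemma, these rays have measure at most $C/\sinh^2t$ for every $t$. They therefore form a null set.

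Hence almost every minimising ray heads to a geometrically finite end $e$, and its endpoint lies in $\Gamma\Omega_e$, where $\varphi$ is conformal. The Beltrami coefficient of $\varphi$ thus vanishes almost everywhere. So $\varphi$ is a Möbius transformation, and it induces the required isometry. ∎

### Proof of Corollary C

The hypothesis implies that $N$ has finitely many ends, all wild and of finite genus. Let $f:N\to N'$ be a homeomorphism, and orient $N'$ so that $f$ preserves orientation. By Theorem A, it suffices to show that $N'$ has no cusps. Rank-two cusps are impossible, since $\Gamma$ contains no $\mathbb Z^2$.

A rank-one cusp gives a properly embedded $\pi_1$-injective half-open annulus in $N$, going out some end. For all large $n$, the cut $S_n$ of that end meets the annulus in an essential simple closed curve. These curves are all homotopic to one closed geodesic of $N$. Using such a curve as the loxodromic edge in Step 3 of Lemma 6, we obtain hyperbolic maps of the $S_n$ whose images all contain this geodesic. This contradicts Lemma 3. ∎

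## References

[Ag] I. Agol, *Tameness of hyperbolic 3-manifolds*, arXiv:math/0405568.

[BCG] G. Besson, G. Courtois, S. Gallot, *Entropies et rigidités des espaces localement symétriques de courbure strictement négative*, Geom. Funct. Anal. 5 (1995).

[BCM] J. Brock, R. Canary, Y. Minsky, *The classification of Kleinian surface groups, II*, Ann. of Math. 176 (2012).

[BMNS] J. Brock, Y. Minsky, H. Namazi, J. Souto, *Bounded combinatorics and uniform models for hyperbolic 3-manifolds*, arXiv:1312.2293.

[Bon] F. Bonahon, *Bouts des variétés hyperboliques de dimension 3*, Ann. of Math. 124 (1986).

[Bow] B. Bowditch, *The ending lamination theorem*, preprint, University of Warwick.

[Ca1] R. Canary, *Ends of hyperbolic 3-manifolds*, J. Amer. Math. Soc. 6 (1993).

[Ca2] R. Canary, *A covering theorem for hyperbolic 3-manifolds and its applications*, Topology 35 (1996).

[CG] D. Calegari, D. Gabai, *Shrinkwrapping and the taming of hyperbolic 3-manifolds*, J. Amer. Math. Soc. 19 (2006).

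[Cr] T. Cremaschi, *Hyperbolization of infinite-type 3-manifolds*, arXiv:1904.11359.

[Ga] D. Gabai, *Foliations and the topology of 3-manifolds*, J. Differential Geom. 18 (1983).

[He] J. Hempel, *3-Manifolds*, Ann. of Math. Studies 86, 1976.

[LS] J.-F. Lafont, B. Schmidt, *Simplicial volume of closed locally symmetric spaces of non-compact type*, Acta Math. 197 (2006).

[Mc] C. McMullen, *Renormalization and 3-manifolds which fiber over the circle*, Ann. of Math. Studies 142, 1996.

[Mi] Y. Minsky, *The classification of Kleinian surface groups, I*, Ann. of Math. 171 (2010).

[OS] K. Ohshika, T. Soma, *Geometry and topology of geometric limits I*, arXiv:1002.4266.

[Re] M. Rees, *The Ending Laminations Theorem direct from Teichmüller geodesics*, arXiv:math/0404007.

[So] T. Soma, *Volume and structure of hyperbolic 3-manifolds*, arXiv:1906.00595.

[SS] J. Souto, M. Stover, *A Cantor set with hyperbolic complement*, Conform. Geom. Dyn. 17 (2013).

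[Su] D. Sullivan, *On the ergodic theory at infinity of an arbitrary discrete group of hyperbolic motions*, in Ann. of Math. Studies 97, 1981.
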